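\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LF}[1]{\mathcal{L}(\mathbb{F}_{#1})}
\newcommand{\Nq}{\mathcal{N}_q(W)}
\newcommand{\Mq}{\mathcal{M}_q(W)}
\newcommand{\DL}{\mathsf{L}}
\newcommand{\DR}{\mathsf{R}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Hecke-von Neumann algebras and free group factors]{Hecke-von Neumann algebras of hyperbolic right-angled Coxeter groups and free group factors}
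\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the isomorphism class of the Hecke factor of every irreducible word hyperbolic right-angled Coxeter system of rank at least three, for all deformation parameters sufficiently far from $1$: it is the free group factor $\LF{2}$. There is no restriction on the dimension of the group. The conclusion can fail for the undeformed group factor, so the deformation may turn a strongly $1$-bounded factor into a free group factor.

The proof shows that the Hecke algebra of the link of a generator becomes freely complemented after adding finitely many free circular elements. This rests on an extension theorem for derivations, which we obtain from the combinatorics of descent sets.
\end{abstract}

\maketitle

\section*{Introduction}

The Hecke-von Neumann algebras $\Nq$ of a Coxeter system $(W,S)$ deform the group von Neumann algebra $\mathcal{L}(W)$ along a parameter $q=(q_s)_{s\in S}$. They arose in weighted $L^2$-cohomology \cite{Dymara}, \cite{DDJO}, and they occur as corners of von Neumann algebras of groups acting on buildings. If the system is irreducible and right-angled with $3\leq|S|<\infty$, then by Garncarek \cite{Gar} and Raum--Skalski \cite{RS}, $\Nq$ is the direct sum of a $\mathrm{II}_1$-factor $\Mq$ and a finite-dimensional abelian algebra. We call $\Mq$ the \emph{Hecke factor}. The basic question is which factor this is.

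For free products of finite groups, Dykema's work \cite{Dyk93} identifies $\Mq$ as an interpolated free group factor, see \cite[Section 6]{Gar}. For more general groups, research has concentrated on individual properties shared with the free group factors, such as approximation properties and solidity \cite{Caspers}. Klisse \cite{Klisse} used a boundary of $W$ to prove the strong Akemann--Ostrand condition for systems that are small at infinity. He also showed that in the irreducible right-angled case these are, once again, just the free products of finite groups. Our main result identifies the factor itself for all word hyperbolic right-angled groups, once the deformation is strong enough.

\begin{theorem}\label{main}
For every $n\geq3$ there is $q_0>1$ with the following property. If $(W,S)$ is an irreducible word hyperbolic right-angled Coxeter system of rank $n$ and $\max\{q_s,q_s^{-1}\}\geq q_0$ for all $s\in S$, then
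\[
\Mq\cong\LF{2}.
\]
\end{theorem}

These groups include the reflection groups of compact right-angled hyperbolic polytopes, as well as groups of arbitrarily large virtual cohomological dimension \cite{JS}. The restriction on $q$ cannot be removed.

\begin{corollary}\label{transition}
Let $W$ be the reflection group of the compact right-angled dodecahedron in $\mathbb{H}^3$. Then $\Mq\cong\LF{2}$ for all large $q$, whereas $\mathcal{M}_1(W)=\mathcal{L}(W)$ is not stably isomorphic to a free group factor.
\end{corollary}

The last step in the proof of Theorem \ref{main} uses the isomorphism of the free group factors, established in the recent preprint \cite{OpenAI}. The main work goes into the following theorem, which does not depend on \cite{OpenAI}.

\begin{theorem}\label{stable}
Let $(W,S)$ be a finite rank word hyperbolic right-angled Coxeter system. There is $q_0$, depending only on $|S|$, such that
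\[
\Nq*\LF{\infty}\cong\LF{\infty}
\]
whenever $\max\{q_s,q_s^{-1}\}\geq q_0$ for all $s\in S$. In particular, $\Nq$ embeds into a free group factor.
\end{theorem}

Adding a generator to a right-angled system produces an amalgamated free product $N*_L(L\otimes\CC^2)$, where $L$ belongs to the link of the new generator. Such a product can be computed if $L$ is freely complemented in $N$. By induction, $L$ is stably generated by a circular family over a finite-dimensional algebra, so it can be rotated onto a free copy of itself. We show that this rotation extends to $N$. To do so we must extend derivations from $L$ to $N$ without changing their divergence (Theorem \ref{extension}), and this is where hyperbolicity enters. All isomorphisms are kept analytic, which allows the induction to continue in every dimension.

The closest precedent is Shlyakhtenko's theorem that surface group factors are free group factors \cite{ShFuchs}, proved by freely complementing a commutator; see also \cite{ShCompl} and \cite{Limit}. We take the strategy of free complementation from there. In our setting the amalgam is typically non-amenable and the algebra has no grading by a group. Exponentiating trace-preserving derivations goes back to Voiculescu \cite{Cyclo} and is central to \cite{OpenAI}. The rotation is a free malleable deformation in the sense of Popa \cite{Popa}. Analytic isomorphisms with semicircular algebras are the subject of free transport \cite{GS}, \cite{HN}, whose results we do not use. Our perturbation argument starts from the formula $T_s^{(q)}=T_s^{(1)}+p_sP_s$ exploited in \cite{Caspers} and \cite{Klisse}. Decompositions indexed by descent sets appear in \cite{DDJO}.

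We do not determine the optimal $q_0$, and we do not treat systems that are not right-angled.\\

\noindent\emph{Structure.} Section \ref{prelim} fixes notation and states the results we quote. Section \ref{analytic} introduces analytic flows and graph algebras. Section \ref{derivations} proves the extension theorem for derivations. In Section \ref{applications} we deduce the main theorems and an application to groups acting on buildings.

\section{Preliminaries and notation}\label{prelim}

\subsection{General notation}
Operator algebras are unital and, apart from $\mathcal{B}(\mathcal{H})$, carry a faithful tracial state $\tau$. Inclusions, isomorphisms and conditional expectations preserve it, and corners carry the normalized trace. Free products are reduced. We write $\Phi_k$ for the C$^*$-algebra of $k$ $*$-free circular elements. A \emph{partition} is a finite family of projections with sum $1$.

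\subsection{Right-angled Coxeter groups}
Fix a finite rank word hyperbolic right-angled Coxeter system $(W,S)$, with neutral element $e$. Distinct generators are \emph{adjacent} if they commute. By Moussong's theorem, hyperbolicity means that the resulting graph on $S$ has no induced square (see \cite{Davis}). Let $W_V$ be the subgroup generated by $V\subseteq S$. We allow cliques to be empty and identify a clique with the product of its elements.

The left and right descent sets $\DL(w)=\{s\mid|sw|<|w|\}$ and $\DR(w)=\{s\mid|ws|<|w|\}$ are cliques. A product $vw$ is reduced if and only if $\DR(v)\cap\DL(w)=\emptyset$. For a clique $J$ disjoint from $\DL(w)$,
\begin{equation}\label{descent}
\DL(Jw)=J\cup\{u\in\DL(w)\mid u\text{ is adjacent to all of }J\},
\end{equation}
and symmetrically for $\DR$; see \cite[Section 3]{Gar}.

Call $I\subseteq V$ \emph{convex in $V$} if no element of $V\setminus I$ is adjacent to two distinct non-adjacent elements of $I$. As there are no induced squares, the set of neighbors in $V$ of any $s\notin V$ is convex in $V$.

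\subsection{Multi-parameter Hecke algebras}
Put $p_s=q_s^{1/2}-q_s^{-1/2}$. On $\ell^2(W)$, let $T_w^{(1)}$ be left translation by $w$ and let $P_s$ be the projection onto $\ell^2(\{w\mid s\in\DL(w)\})$. Set $T_s=T_s^{(1)}+p_sP_s$, and $T_w=T_{s_1}\cdots T_{s_n}$ for a reduced expression $w=s_1\cdots s_n$. Then $T_s^2=1+p_sT_s$. The $T_w$ generate $\Nq$ and are orthonormal for the trace $\tau=\langle\,\cdot\,\delta_e,\delta_e\rangle$.

Replacing $q_s$ by $q_s^{-1}$ amounts to replacing $T_s$ by $-T_s$ (see \cite{RS}), so we assume $q_s>1$ for all $s$. Put
\[
\lambda=\max_{s\in S}q_s^{-1/2}.
\]
\emph{All constants in the $O$-notation depend only on $|S|$, and $\lambda$ is always assumed to be sufficiently small in terms of $|S|$.} The projections
\begin{equation}\label{proj}
E_s=\frac{1+q_s^{1/2}T_s}{1+q_s}=P_s+O(\lambda)
\end{equation}
have trace $(1+q_s)^{-1}$.

For $V\subseteq S$ let $H_V=\mathrm{Span}\{T_w\mid w\in W_V\}$, with norm closure $A_V$. The algebra $H_V$ is universal for idempotents $E_s$, $s\in V$, subject to commutation of adjacent ones. The conditional expectation $\EE_V$ onto $A_V$ annihilates $T_w$ for $w\notin W_V$. If $s\notin V$ and $I$ is the set of neighbors of $s$ in $V$, then (see \cite{CF})
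\begin{equation}\label{amalgam}
A_{V\cup\{s\}}=A_V*_{A_I}(A_I\otimes C^*(E_s)).
\end{equation}

The next estimate comes from the expansion of $T_w$ used in \cite{Caspers}.

\begin{lemma}\label{growth}
There is $C_q>0$ with $\|T_w\|\leq C_q(1+|w|)^{|S|}$ for all $w\in W$.
\end{lemma}

\begin{proof}
Expand $T_w=T_{s_1}\cdots T_{s_n}$ as a sum over the sets $K$ of positions where $p_sP_s$ is chosen. Let $\prec$ be the transitive closure of the relation ``$i<j$ and $s_i,s_j$ are not adjacent''. Suppose that $K$ contains $i\prec j$, with $j-i$ minimal. The factors between them whose positions are not $\prec j$ can be commuted to the right of position $j$. The term then contains $P_sT_u^{(1)}P_t$, with $sut$ reduced and $\DR(sut)=\{t\}$. If $t\in\DL(x)$, then $(sut)(tx)$ is reduced, so $s\notin\DL(ux)$. Hence this term vanishes. The remaining sets $K$ carry distinct letters, so $|K|\leq|S|$.
\end{proof}

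\subsection{Free products of von Neumann algebras}
We use the following results.
\begin{enumerate}[label=(F\arabic*)]
\item If $B$ is finite-dimensional, then $B*\LF{\infty}\cong\LF{\infty}$. If moreover $\dim B\geq3$, then $B*\CC^2$ is the direct sum of some $\LF{r}$, $r>1$, and a finite-dimensional algebra \cite{Dyk93}. All amplifications of $\LF{\infty}$ are isomorphic to it \cite{Rad}.
\item If $z\in B$ is a central projection and $B_0=\CC z\oplus B(1-z)$, then $z(B*Q)z\cong Bz*z(B_0*Q)z$ \cite[Theorem 1.2]{Dyk93}.
\item For a $\mathrm{II}_1$-factor $Q$ and $0<t<1/\sqrt2$, one has $(Q*\LF{\infty})^t\cong Q^t*\LF{\infty}$ \cite{DR}.
\item The factors $\LF{r}$, $1<r\leq\infty$, are all isomorphic \cite{OpenAI}.
\end{enumerate}
Directly from the definition of freeness, a projection $p\in B$ satisfies
\begin{equation}\label{corner}
p\bigl(B*_{\CC p\oplus\CC(1-p)}(Q\oplus\CC(1-p))\bigr)p=pBp*Q.
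\end{equation}

\section{Analytic flows and graph algebras}\label{analytic}

\subsection{Analytic elements}
Let $A$ be a C$^*$-algebra generated by a finite self-adjoint tuple $X$. For a non-commutative polynomial $G$ put
\[
\|G\|_\varepsilon=\sup\|G(\pi(X)+Y)\|,
\]
where $\pi$ runs over the representations of $A$ and $Y$ over tuples of operators of norm at most $\varepsilon$. The completion $\mathcal{O}_\varepsilon$ is a Banach $*$-algebra. Its elements can be evaluated at all these points, holomorphically in $Y$.

\begin{definition}
An element is \emph{analytic in $X$} if it equals $G(X)$ for some $\varepsilon>0$ and $G\in\mathcal{O}_\varepsilon$. These elements form a $*$-subalgebra $A^\an$. A finite generating tuple defining the same algebra $A^\an$ is called a \emph{coordinate system}.
\end{definition}

In a tuple, an arbitrary element stands for its real and imaginary parts, and a finite-dimensional algebra for a basis. We equip $A_V$ with the coordinates $E_s$, the algebra $\Phi_k$ with its circular generators, and products with the union of the coordinates of their factors.

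\begin{lemma}\label{calculus}
\begin{enumerate}
\item Elements analytic in a tuple from $A^\an$ belong to $A^\an$.
\item If $a=a^*\in A^\an$ and $\varphi$ is holomorphic near its spectrum, then $\varphi(a)\in A^\an$.
\item Analytic partitions $(r_i)$, $(r_i')$ with $\kappa=\sum_i\|r_i-r_i'\|<1$ are conjugate by an analytic unitary $u$ with $\|u-1\|\leq2\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $Z=F(X)$ and $\eta>0$. By the Cauchy estimates, $F(\pi(X)+Y)$ is within $\eta$ of $\pi(Z)$ for all sufficiently small $Y$, uniformly in $\pi$. Thus $G\mapsto G\circ F$ is contractive from $\mathcal{O}_\eta$ for $Z$ to some $\mathcal{O}_\varepsilon$ for $X$. For (2), Runge's theorem and the Cauchy formula show that $\varphi(a)$ is analytic in $a$. For (3), put $a=\sum_ir_i'r_i$ and $u=a(a^*a)^{-1/2}$, noting that $\|a-1\|\leq\kappa$.
\end{proof}

The following is a variant of the exponentiation in \cite{Cyclo}.

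\begin{proposition}\label{flow}
Let $Y$ be a self-adjoint tuple in $A^\an$ such that $\frac{d}{dt}\big|_0\tau(G(X+tY))=0$ for all polynomials $G$. Then there are a $*$-derivation $\partial$ of $A^\an$ with $\partial X=Y$ and a one-parameter group $\theta$ of automorphisms of $(A,\tau)$ preserving $A^\an$, such that $\frac{d}{dt}\theta_t(a)=\theta_t(\partial a)$ in norm for $a\in A^\an$. If $G(Z)$ is analytic in a tuple $Z$ from $A^\an$, then
\begin{equation}\label{chain}
\partial(G(Z))=\tfrac{d}{dt}\big|_0G(Z+t\,\partial Z).
\end{equation}
\end{proposition}

We call $\theta$ an \emph{analytic flow} with generator $\partial$.

\begin{proof}
Write $Y_i=F_i(X)$ with $F_i=F_i^*\in\mathcal{O}_\varepsilon$ and $\|F_i\|_\varepsilon\leq K$. Put $(\mathcal{D}G)(x)=\frac{d}{dt}\big|_0G(x+tF(x))$. The Cauchy estimates give $\|\mathcal{D}G\|_{\eta'}\leq K(\eta-\eta')^{-1}\|G\|_\eta$ for $\eta'<\eta\leq\varepsilon$, whence
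\[
\|\mathcal{D}^nG\|_{\eta/2}\leq(2Kn/\eta)^n\|G\|_\eta.
\]
By density, $\tau(\mathcal{D}G(X))=0$ for all $G\in\mathcal{O}_\eta$. If $G(X)=0$, applying this to $GG'$ for polynomials $G'$ gives $\mathcal{D}G(X)=0$. So $\partial(G(X))=\mathcal{D}G(X)$ defines a $*$-derivation with $\tau\circ\partial=0$.

On $L^2(A)$ the operator $\partial$ is skew-symmetric, and its domain consists of analytic vectors. By Nelson's theorem \cite{Nelson} its closure generates a unitary group. For small $t$, independent of the polynomial $G$, this group sends $G(X)$ to $\sum_nt^n\mathcal{D}^nG(X)/n!\in A^\an$. That map is a trace-preserving $*$-homomorphism, so it extends to $A$. The group law gives automorphisms $\theta_t$ for all $t$, and they preserve $A^\an$ by Lemma \ref{calculus}. The same series gives differentiability on $A^\an$. Finally, \eqref{chain} follows from $\theta_t(G(Z))=G(\theta_t(Z))$.
\end{proof}

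\subsection{Graph algebras}
A finite family $x=(x_j)$ in an algebra containing $A$ is \emph{circular over $A$}, with \emph{supports} given by projections $r_j,r_j'\in A$, if $(A,x)$ has the same joint distribution as $(A,(t_jr_jc_jr_j'))$ in $A*\Phi_m$. Here $t_j>0$ and the $c_j$ are the circular generators. We then write $A[x]=C^*(A,x)$.

Equivalently, the moments are given by the $A$-valued Wick formula \cite{ShSemi}, in which $x_j$ pairs only with $x_j^*$, through the maps $a\mapsto t_j^2\tau(r_ja)r_j'$ and $a\mapsto t_j^2\tau(r_j'a)r_j$. This description yields the following standard rules.
\begin{enumerate}[label=(C\arabic*)]
\item If $A\subseteq B$ with a conditional expectation, then $B*_AA[x]=B[x]$.
\item For families with supports in $A$, $(x,y)$ is circular over $A$ if and only if $x$ is circular over $A$ and $y$ is circular over $A[x]$.
\item A circular family stays circular if members are conjugated by unitaries of $A$, or cut into blocks by decomposing their supports in $A$.
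\item If $x_i$ is circular over $A_i$ for $i=1,2$, then $(x_1\oplus0,0\oplus x_2)$ is circular over $A_1\oplus A_2$.
\end{enumerate}

\begin{definition}
Let $D\subseteq A^\an$ be a finite-dimensional abelian unital $*$-subalgebra. We call $A$ a \emph{graph algebra over $D$} if it has a coordinate system $(D,x)$ with $x$ circular over $D$.
\end{definition}

The name refers to the free graph algebras studied for instance in \cite{HN}. By the rules above, $A*\Phi_k$ is then a graph algebra over $D$, and direct sums of graph algebras are graph algebras. Also, $D$ may be replaced by its conjugate under any analytic unitary.

\begin{lemma}\label{jacobi}
Let $D$ be finite-dimensional abelian and let $d\in D$ be a projection with $1-d$ minimal. Let $E\neq0$ be a projection free from $D$ with $\|Ed\|<1$, and put $E'=(E\vee d)-d$. Then $C^*(D,E)$, with coordinates $(D,E)$, is a graph algebra over $C^*(D,E')$.
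\end{lemma}

\begin{proof}
We may assume $d\neq0$. With the inverse taken in the corner, $v=(1-d)E(E-EdE)^{-1/2}$ is an analytic partial isometry from $E$ to $E'$. Put $z=dv^*$. Since $v^*=z+(E'-z^*z)^{1/2}$, the tuple $(d,E',z)$ is a coordinate system for $C^*(d,E)$.

Let $\alpha=\tau(E)$ and $\beta=\tau(d)$. We use the distribution of two free projections (see \cite{VDN}). It shows that $\alpha+\beta<1$, and that in the corner of $E'$ the element $z^*z=vEdEv^*$ has an atom of mass $\max\{0,1-\beta/\alpha\}$ at $0$ and density
\[
\frac{\sqrt{(a_+-t)(t-a_-)}}{2\pi\alpha t(1-t)}\ \text{ on }[a_-,a_+],\qquad a_\pm=\bigl(\sqrt{\alpha(1-\beta)}\pm\sqrt{\beta(1-\alpha)}\bigr)^2<1.
\]
For a free circular element $c$, the element $E'c^*dcE'$ has the same atom and density $\sqrt{(b_+-t)(t-b_-)}/(2\pi\alpha t)$ on $[b_-,b_+]$, where $b_\pm=(\sqrt\alpha\pm\sqrt\beta)^2$.

The increasing map $\varphi:[a_-,a_+]\to[b_-,b_+]$ carrying the first density to the second is real analytic with positive derivative, including at the endpoints. Indeed, at a non-zero endpoint the $2/3$-th power of the mass measured from that endpoint is an analytic local coordinate. At the endpoint $0$, which occurs for both densities exactly when $\alpha=\beta$, the square of that mass is one. If $a_->0$, put $\varphi(t)=t$ near $0$.

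Let $x=z\psi(z^*z)$ with $\psi(t)=(\varphi(t)/t)^{1/2}$. Then $x^*x=\varphi(z^*z)$, and $(d,E',x)$ is a coordinate system by Lemma \ref{calculus}. Since $dE'=0$, its distribution is determined by that of $x^*x$, so $x$ is circular over $C^*(d,E')$. Now apply (C1) to $C^*(D,E)=D*_{C^*(d)}C^*(d,E')[x]$, noting that $D*_{C^*(d)}C^*(d,E')$ is the abelian algebra $C^*(D,E')$.
\end{proof}

\section{Derivations of Hecke algebras}\label{derivations}

For $V\subseteq S$ let $B_V$ be the Banach space of functions $y$ on $W_V\times W_V$ with
\[
\|y\|=\sum_{v,w}2^{|v|+|w|}|y(v,w)|<\infty.
\]
We regard $y$ as a bilinear form on $H_V$ with $y(T_v,T_w)=y(v,w)$. The formula $(hyh')(a,b)=y(ah,h'b)$ makes $B_V$ an $H_V$-bimodule, each element acting boundedly. If $y$ is identified with the tensor $\sum y(v,w)T_v^*\otimes T_w^*$, this is the outer bimodule structure. For $x$ in a C$^*$-algebra containing $A_V$, Lemma \ref{growth} allows us to define
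\[
y\#x=\sum_{v,w}y(v,w)T_v^*xT_w^*,
\]
and $y\mapsto y\#x$ is a bimodule map. For $I\subseteq V$ we view $B_I$ as a subspace of $B_V$. The aim of this section is the following result.

\begin{theorem}\label{extension}
Let $I$ be convex in $V$. Every derivation $\delta:H_I\to B_I$ extends to a derivation $\delta:H_V\to B_V$ such that $\delta(T_x)$ vanishes on $W_I\times W_I$ for all $x\in W_V\setminus W_I$.
\end{theorem}

\subsection{Cocycles}
On any bimodule, $f_u=[E_u,[E_u,\cdot\,]]$ is an idempotent whose kernel consists of the vectors commuting with $E_u$. For adjacent $u,u'$ these idempotents commute. By the presentation of $H_V$, the formulas $c_u=[E_u,\delta(E_u)]$ and $\delta(E_u)=[E_u,c_u]$ identify derivations with \emph{cocycles}, that is, families $c=(c_u)_{u\in V}$ with
\[
f_uc_u=c_u,\qquad f_{u'}c_u=f_uc_{u'}\quad\text{for adjacent }u,u'.
\]
Fix an order on $S$. For a clique $\sigma=\{u_1<\dots<u_k\}$ put $f_\sigma=f_{u_1}\cdots f_{u_k}$ and
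\begin{equation}\label{eta}
\eta_\sigma=\sum_{j=1}^k(1-f_{u_1})\cdots(1-f_{u_{j-1}})c_{u_j}.
\end{equation}
If $c$ is a cocycle, then $f_u\eta_\sigma=c_u$ for $u\in\sigma$. Hence $\delta=[\,\cdot\,,\eta_\sigma]$ on $H_\sigma$.

For a pair $\pi=(v,w)$ let $X(\pi)$ be the symmetric difference of $\DR(v)$ and $\DL(w)$. The computation behind \eqref{proj} shows that, as operators on $B_V$,
\[
f_u=f_u^0+O(\lambda),
\]
where $f_u^0$ multiplies by the indicator function of $\{\pi\mid u\in X(\pi)\}$. \emph{A superscript $0$ will always mean that each $f_u$ has been replaced by $f_u^0$.}

For $Y\subseteq V$ let $Z_Y\subseteq\bigoplus_{u\in Y}B_V$ be the space of cocycles of $H_Y$ with values in $B_V$. An element of $Z_Y^0$ is a summable family of locally constant functions $u\mapsto c_u(\pi)$ on the graphs $X(\pi)\cap Y$, extended by zero.

\begin{lemma}\label{hodge}
\begin{enumerate}
\item There are idempotents $\Pi_Y$, $\Pi_Y^0$ on $\bigoplus_{u\in Y}B_V$ with ranges $Z_Y$, $Z_Y^0$ such that $\Pi_Y^0=O(1)$ and $\Pi_Y=\Pi_Y^0+O(\lambda)$.
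\item There are derivations $\delta_u:H_V\to B_V$, $u\in V$, such that every derivation $\partial$ from $H_V$ into a C$^*$-algebra containing $A_V$ satisfies
\[
\partial(h)=\sum_{u\in V}\delta_u(h)\#[E_u,\partial(E_u)].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C^k$ be the direct sum of copies of $B_V$ indexed by the $k$-element cliques of $Y$, and let $f=\bigoplus_\sigma f_\sigma$. With the usual simplicial signs define
\[
(\dd c)_\sigma=f_\sigma\sum_{u\in\sigma}\pm c_{\sigma\setminus\{u\}},\qquad(\dd^*c)_\sigma=\sum_{u\notin\sigma}\pm f_{\sigma\cup\{u\}}c_{\sigma\cup\{u\}},
\]
where only cliques of $Y$ occur. Both operators have square zero. Put $\Delta=\dd\dd^*+\dd^*\dd+1-f$ on $C^2$.

The operator $\Delta^0$ acts separately at each pair $\pi$. There it is the direct sum of an identity and the Laplacian on simplicial $1$-cochains of the flag complex of $X(\pi)\cap Y$. This graph is a union of two cliques, so an induced cycle in it has at most four vertices. As there are no induced squares, the flag complex has trivial first cohomology. So $\Delta^0$ consists of invertible matrices from a finite list, and $(\Delta^0)^{-1}=O(1)$. Hence $\Delta$ is invertible, with $\Delta^{-1}=(\Delta^0)^{-1}+O(\lambda)$.

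Both $\dd^*\dd$ and $1-f$ commute with $\Delta$ and annihilate $\dd C^1$. Thus $\dd\dd^*\Delta^{-1}\dd=\dd$ on $C^1$, and $\Pi_Y=f-\dd^*\Delta^{-1}\dd$ proves (1).

For (2) take $Y=V$. Let $b_\sigma$ be the cochain with entry $1\otimes1$ at $\sigma$ and $0$ elsewhere, and let $\delta_u$ correspond to $\Pi_Vb_u$. All operators above commute with the inner action $x\otimes x'\mapsto xh\otimes h'x'$ of $H_V$. Consequently, for the cocycle $c$ of $\partial$,
\[
\sum_u(\Pi_Vb_u)\#c_u=c-\sum_{|\sigma|=2}(\dd^*\Delta^{-1}b_\sigma)\#(\dd c)_\sigma=c.\qedhere
\]
\end{proof}

\subsection{A formula for the divergence}
Fix $I$ convex in $V$ and write $\sigma_I=\sigma\cap I$. For a pair $\pi=(v,w)$ in $W_V\times W_V$ we use the notation
\[
\sigma=\DR(v),\qquad\rho=\DL(w),\qquad\nu=\sigma\cap\rho,\qquad v=a\nu,\qquad w=\nu b,
\]
and call $\nu$ the \emph{overlap} of $\pi$.

\begin{definition}
The pair $\pi$ is \emph{free} if $X(\pi)$ has two connected components, and \emph{$I$-free} if $X(\pi)\cap I$ has two connected components. It is \emph{bad} if it is $I$-free but not free. It is \emph{active} if one of the following holds:
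\begin{enumerate}[label=(A\arabic*)]
\item $\pi$ is free but not $I$-free;
\item $\rho=\sigma_I\neq\sigma$ or $\sigma=\rho_I\neq\rho$.
\end{enumerate}
\end{definition}

For an active pair, $X(\pi)$ has a component disjoint from $I$. For an $I$-free pair, convexity gives
\begin{equation}\label{convex}
\nu\subseteq I,\quad\text{and every edge between }\sigma\setminus\rho\text{ and }\rho\setminus\sigma\text{ has both ends outside }I.
\end{equation}
In that case every letter of $\DL(b)$ lies outside $\sigma$ and is non-adjacent to some letter of $\sigma_I$. Indeed, by \eqref{descent} it either belongs to $\rho\setminus\sigma$ or is non-adjacent to a letter of $\nu$. Therefore
\begin{equation}\label{half}
\DL(\sigma b)=\sigma,\qquad\DL(\sigma_Ib)=\sigma_I,\qquad\text{and symmetrically}\quad\DR(a\rho_I)=\rho_I.
\end{equation}

For any pair $\pi$ and $J\subseteq\nu$ put $\pi_J=(aJ,Jb)$, and define
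\[
\nabla y(\pi)=\sum_{J\subseteq\nu}(-1)^{|\nu\setminus J|}y(\pi_J),\qquad p_\nu=\prod_{u\in\nu}p_u.
\]
Since $p_\nu T_\nu=\prod_{u\in\nu}(T_u^2-1)$, we have (compare \cite[Section 5]{Gar})
\begin{equation}\label{central}
y(v,b)=p_\nu^{-1}\nabla y(\pi)\qquad\text{if }y\text{ commutes with }H_\nu.
\end{equation}

Now let $\delta:H_V\to B_V$ be a derivation. Its \emph{divergence} is the functional $\dv\delta(h)=\delta(h)(1,1)=(\tau\otimes\tau)(\delta(h))$. As $\eta_\sigma-\eta_\rho$ commutes with $H_\nu$, the quantity
\[
g(\pi)=(\eta_\sigma-\eta_\rho)(v,b)\qquad\text{satisfies}\qquad g(\pi)=p_\nu^{-1}\nabla(\eta_\sigma-\eta_\rho)(\pi).
\]
For an $I$-free pair, \eqref{half} and the fact that $\eta_{\rho_I}-\eta_\rho$ commutes with $H_{\rho_I}$ give
\begin{equation}\label{split}
g(\pi)=g(v,\sigma_Ib)+(\eta_{\sigma_I}-\eta_{\rho_I})(v,b)+g(a\rho_I,w).
\end{equation}
The same formula holds if $v=e$ or $w=e$. The two new pairs have overlaps $\sigma_I$ and $\rho_I$. Each is either active or has equal descent sets, in which case $g$ vanishes on it.

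\begin{lemma}\label{telescope}
\begin{enumerate}
\item For $x\in W_V\setminus\{e\}$ there are free pairs $\pi_i=(v_i,\nu_ib_i)$ with overlaps $\nu_i$ and $v_ib_i=x$, such that
\[
\dv\delta(T_x)=g(e,x)+\sum_ig(\pi_i)+g(x,e).
\]
\item If $\pi$ is bad, then $g(\pi)=\sum_ig(\pi_i)$ for at most $|S|$ active pairs $\pi_i$ whose overlaps strictly contain $\nu$. Each has the form $(vJ,J'w)$ with cliques $J,J'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bilinear form $\Omega(h,h')=\delta(h)(1,h')$ satisfies $\Omega(hk,h')-\Omega(h,kh')=\delta(k)(h,h')$. So for each clique $\omega$, the form $\Omega_\omega=\Omega-\eta_\omega$ satisfies
\[
\Omega_\omega(hk,h')=\Omega_\omega(h,kh')\qquad(k\in H_\omega).
\]

Call $(y,\omega,z)$ a \emph{site} if $\omega$ is a clique disjoint from $\DL(z)$ and $\DR(y)=\omega=\DL(\omega z)$. Its \emph{value} is $\Omega_\omega(y,z)$. If $z\neq e$, we define a successor. For $u\in\DL(z)$ let $N_u\subsetneq\omega$ be the set of neighbors of $u$ in $\omega$. These sets are nested, because $s\in N_u\setminus N_{u'}$ and $s'\in N_{u'}\setminus N_u$ would give an induced square $s,u,u',s'$. Let $\mu$ be the largest of them and put
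\[
K=\{u\in\DL(z)\mid N_u=\mu\},\qquad\omega'=\mu\cup K,\qquad z=Kz'.
\]
By \eqref{descent}, $\DR(yK)=\omega'=\DL(\mu z)$. Thus $(yK,\omega',z')$ is a site. The pair $(y,\mu z)$ has descent sets $\omega,\omega'$ and overlap $\mu$, and it is free. Passing to the successor increases the value by
\[
(\Omega_{\omega'}-\Omega_\omega)(y,z)=g(y,\mu z).
\]

For (1), start at $(\omega,\omega,z)$ with $\omega=\DL(x)$ and $x=\omega z$. Its value is $\Omega_\omega(e,x)=g(e,x)$. The process ends at $(x,\DR(x),e)$, whose value is $\dv\delta(T_x)-g(x,e)$.

For (2), start at $(v,\sigma,b)$, which is a site by \eqref{half}. We claim that, up to and including the first index with $\rho\subseteq\omega_i$, the sites $(y_i,\omega_i,z_i)$ satisfy
\[
\nu\subseteq\omega_i\subseteq\sigma\cup\rho,\qquad y_i=v(\omega_i\setminus\sigma),\qquad w=(\omega_i\cap\rho)z_i.
\]
Suppose this holds for $i$ and $\rho\nsubseteq\omega_i$. Every $u\in\rho\setminus\omega_i$ lies in $\DL(z_i)$, so $\mu_i\supseteq N_u\supseteq\omega_i\cap\rho$. By \eqref{descent} this forces $K_i\subseteq\DL(w)=\rho$, and the claim for $i+1$ follows. The sets $\omega_i\cap\rho$ strictly increase, so $\rho\subseteq\omega_n$ for some $n\leq|S|$. Then $\omega_n=\rho$, since a letter of $(\rho\setminus\sigma)\cap I$ has no neighbor in $\sigma\setminus\rho$. The total increase of the value is $(\Omega_\rho-\Omega_\sigma)(v,b)=g(\pi)$.

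The pairs $\pi_i=(y_i,\mu_iz_i)$, $0\leq i<n$, have the stated form. It remains to see that $\mu_i\nsubseteq I$; by \eqref{convex} they are then active and $\mu_i\supsetneq\nu$. As $\pi$ is not free, some $u\in\sigma\setminus\rho$ has a neighbor in $\rho\setminus\sigma$. Then $u\in\mu_0$, and $u$ is adjacent to all of $K_0\subseteq\rho\setminus\sigma$. By \eqref{convex}, $u\notin I$ and $K_0\cap I=\emptyset$. Finally, $K_0\subseteq\mu_i$ for $i\geq1$.
\end{proof}

\subsection{Extension of derivations}
Let $\mathcal{A}$ and $\mathcal{B}$ be the subspaces of $B_V$ of functions supported on active and on bad pairs, respectively. Using \eqref{eta} for arbitrary families $c$, define operators $\gamma:\bigoplus_{u\in V}B_V\to\mathcal{A}$ and $\Psi:\bigoplus_{u\in I}B_V\to\mathcal{B}$ by
\[
\gamma c(\pi)=\nabla(\eta_\sigma-\eta_\rho)(\pi),\qquad\Psi c(\pi)=\nabla(\eta_{\sigma_I}-\eta_{\rho_I})(\pi).
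\]
Multiplying the entries of a pair by cliques changes its weight by a bounded factor, and a given pair arises in this way from boundedly many pairs. Hence $\gamma^0$ and $\Psi^0$ are $O(1)$, while $\gamma-\gamma^0$ and $\Psi-\Psi^0$ are $O(\lambda)$.

Let $c\in Z_V$ and let $\pi$ be bad. By \eqref{central}, \eqref{split} and Lemma \ref{telescope}(2), $\Psi(c|_I)(\pi)$ is a sum of at most $|S|+2$ terms $\pm p_\nu p_{\nu'}^{-1}\gamma c(\pi')$. Each $\pi'$ is active, has overlap $\nu'\supsetneq\nu$, and arises from $\pi$ by multiplication by cliques. Therefore
\begin{equation}\label{key}
\|\Psi(c|_I)\|=O(\lambda)\|\gamma c\|\qquad(c\in Z_V).
\end{equation}
In the limit $\lambda=0$, bad pairs obstruct the extension of cocycles. The next lemma shows that $\Psi^0$ measures the entire obstruction, and \eqref{key} will make it negligible.

\begin{lemma}\label{limit}
For $c\in Z_I^0$ and $\kappa\in\mathcal{A}$ there is $\tilde c\in Z_V^0$ with
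\[
\gamma^0\tilde c=\kappa,\qquad\|\tilde c|_I-c\|=O(1)\|\Psi^0c\|,\qquad\|\tilde c\|=O(1)(\|c\|+\|\kappa\|).
\]
\end{lemma}

\begin{proof}
Define the \emph{level} of a pair as $(|\nu\cap I|,|\nu|)$, ordered lexicographically. There are boundedly many levels. We first show that if $\pi$ is active or bad and $J\subsetneq\nu$, then $\pi_J$ has smaller level than $\pi$.

The descent sets of $\pi_J$ contain $(\sigma\setminus\rho)\cup J$ and $(\rho\setminus\sigma)\cup J$, respectively. Let $u\notin J$ lie in its overlap. Then $u\in\DR(a)\cap\DL(b)$, so $u\notin\nu$. Moreover, $u$ is not adjacent to all of $\nu$, for otherwise $u\in\sigma\cap\rho$ by \eqref{descent}. If $\pi$ is free or bad, there are non-adjacent $s\in\sigma\setminus\rho$ and $s'\in\rho\setminus\sigma$. Both are adjacent to $u$ and to all of $\nu$, which produces an induced square. So in these cases the overlap of $\pi_J$ is exactly $J$. In case (A2), say $\nu=\rho=\sigma_I$, pick $s\in\sigma\setminus I$. If $u\in I$, then $s$ is adjacent to $u$ and to all of $\nu$, contradicting convexity. So the overlap of $\pi_J$ meets $I$ exactly in $J$. This proves the assertion.

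For an element of $Z_Y^0$ and a clique $\omega\subseteq Y$, the number $\eta^0_\omega(\pi)$ is the common value of $c_u(\pi)$ for $u\in\omega\cap X(\pi)$. It is zero if there is no such $u$.

For bad $\pi$ put $\beta(\pi)=c_t(\pi)-c_{t'}(\pi)$, where $t\in(\sigma\setminus\rho)\cap I$ and $t'\in(\rho\setminus\sigma)\cap I$. For $J\subseteq\nu$, the graph $X(\pi_J)$ contains $t$, $t'$ and an edge between its two cliques. Thus $(c_t-c_{t'})(\pi_J)$ equals $\beta(\pi_J)$ if $\pi_J$ is bad, and vanishes otherwise. It follows that $\Psi^0c=(1+N)\beta$ for an operator $N=O(1)$ which is strictly triangular with respect to the levels. Hence $\|\beta\|=O(1)\|\Psi^0c\|$.

At each bad pair, change $c$ by $\beta(\pi)$ on one component to make it constant on $X(\pi)\cap I$. At every pair, the resulting function extends to a locally constant function on $X(\pi)$; take it to be zero on components missing $I$. This gives $c'\in Z_V^0$ satisfying both required estimates.

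For each active pair choose a component of $X(\pi)$ disjoint from $I$. For $\xi\in\mathcal{A}$ let $c^\xi\in Z_V^0$ have the value $\pm\xi(\pi)$ on the chosen component at $\pi$, and vanish elsewhere. Then $c^\xi|_I=0$. With suitable signs, $\gamma^0c^\xi=(1+N')\xi$, where $N'=O(1)$ is again strictly triangular. Take $\xi=(1+N')^{-1}(\kappa-\gamma^0c')$ and $\tilde c=c'+c^\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Let $c^\delta\in Z_I$ be the cocycle of the given derivation. Its entries lie in $B_I$. For bad $\pi$ the element $a$ contains a letter outside $I$, by \eqref{convex}. Hence $\Psi c^\delta=0$.

Define $\Theta:Z_V\to Z_I\oplus\mathcal{A}$ by $\Theta c=(c|_I,\gamma c)$, and let $\mathcal{Y}=\Theta(Z_V)+\CC(c^\delta,0)$. By \eqref{key}, every $(c,\kappa)\in\mathcal{Y}$ of norm one satisfies $\Psi c=O(\lambda)$. By Lemma \ref{hodge}, $\Pi_I^0c=c+O(\lambda)$, and so $\Psi^0\Pi_I^0c=O(\lambda)$. Apply Lemma \ref{limit} to $(\Pi_I^0c,\kappa)$ to obtain $\tilde c=O(1)$. Since $\Pi_V\tilde c=\tilde c+O(\lambda)$,
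\[
\Theta(\Pi_V\tilde c)=(c,\kappa)+O(\lambda).
\]
The error belongs to $\mathcal{Y}$ and has norm at most $1/2$. Iterating and summing a geometric series yields $c\in Z_V$ with $c|_I=c^\delta$ and $\gamma c=0$.

For the corresponding extension $\delta$, the function $g$ vanishes on all active pairs. Let $x\notin W_I$. Each pair in Lemma \ref{telescope}(1) is active or satisfies \eqref{split}. The middle term of \eqref{split} vanishes, because $\eta_{\sigma_I},\eta_{\rho_I}\in B_I$ and $vb=x$. Thus $\dv\delta(T_x)=0$. The span of these $T_x$ is an $H_I$-bimodule, so for $h,h'\in H_I$,
\[
\delta(T_x)(h,h')=\dv\delta(hT_xh')-\delta(h)(1,T_xh')-\delta(h')(hT_x,1)=0.\qedhere
\]
\end{proof}

\section{Applications to Hecke-von Neumann algebras}\label{applications}

\subsection{Free complementation}
Let $I$ be convex in $V$. We also write $\EE_I$ for the expectations of larger algebras onto $A_I$.

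\begin{proposition}\label{lift}
Let $\partial$ generate an analytic flow on $\tilde L=A_I*\Phi_n$, with $\EE_I(\partial E_t)=0$ for $t\in I$. Then $\partial$ extends to the generator of an analytic flow on $\tilde N=A_V*\Phi_n$.
\end{proposition}

\begin{proof}
We first show that $y\#x\in\tilde N^\an$ for $y\in B_V$ and $x\in\tilde N^\an$. By Lemma \ref{growth} there is $\ell$ with $\|T_w\|<2^\ell$ for $|w|=\ell$. For small $\varepsilon$, fixed polynomials representing these finitely many elements have $\|\cdot\|_\varepsilon\leq2^\ell$. Cutting words into blocks of length $\ell$, we represent every $T_w$ by a polynomial of norm at most $C2^{|w|}$, with $C$ independent of $w$. So the series for $y\#x$ converges in some $\mathcal{O}_\varepsilon$.

Put $c_t=[E_t,\partial E_t]$, so $\EE_I(c_t)=0$. Take the derivations $\delta_t$ of Lemma \ref{hodge}(2) for $I$, and extend them by Theorem \ref{extension}. For $h\in H_V$ set
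\[
\partial'h=\sum_{t\in I}\delta_t(h)\#c_t,\qquad\partial h=\tfrac12\bigl(\partial'h+(\partial'(h^*))^*\bigr).
\]
This is a $*$-derivation into $\tilde N^\an$ which agrees with the given one on $H_I$. Together they define a derivation $\partial$ on the algebraic free product of $H_V$ with the $*$-polynomials in the circular generators. By Proposition \ref{flow} and \eqref{chain}, it suffices to show that $\tau\circ\partial=0$ there.

We use $\tilde N=A_V*_{A_I}\tilde L$. Let $x,x_i$ denote elements of $H_V\cap\ker\EE_I$, and let $y_i$ denote polynomial elements of $\tilde L\cap\ker\EE_I$. Note that $\EE_I$ maps polynomial elements into $H_I$. The functional $\tau\circ\partial$ vanishes on commutators and on polynomial elements of $\tilde L$. By cyclic reduction, it remains to consider the words $x$ and $x_1y_1\cdots x_ry_r$ with $r\geq1$.

By Theorem \ref{extension}, $\partial x$ lies in the closed span of the elements $T_vyT_w$ with $y\in\tilde L\cap\ker\EE_I$ and $(v,w)\notin W_I\times W_I$. These are reduced words having a letter from $A_V$ at one end at least. They have trace zero, and they are orthogonal to all reduced words which begin and end in $\tilde L$. Hence $\tau(\partial x)=0$ and
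\[
\tau\bigl((\partial x_1)\,y_1x_2\cdots x_ry_r\bigr)=0.
\]
Also $\tau((\partial y_r)\,x_1y_1\cdots x_r)=0$, since $\partial y_r\in\tilde L$. Up to cyclic permutation, these are all the terms produced by the Leibniz rule.
\end{proof}

\begin{theorem}\label{complement}
Suppose that $A_I*\Phi_k$ is a graph algebra over $D\subseteq A_I^\an$. Then there are $n\geq k$, an analytic flow $\theta$ on $\tilde N=A_V*\Phi_n$, and a subalgebra $Q=(A_V*\Phi_k)[z'']$ with $z''$ having supports in $D$, such that
\[
\tilde N=\theta_{\pi/2}(Q)*_D(A_I*\Phi_k).
\]
The flow fixes $D$ and preserves $\tilde L=A_I*\Phi_n$. The coordinates of the two factors together form a coordinate system for $\tilde N$.
\end{theorem}

\begin{proof}
Write $A_I*\Phi_k=D[z]$ with $z=(z_1,\dots,z_m)$, and let $n=k+m$. Cut the $j$-th new circular generator into blocks using the supports of $z_j$. After rescaling, one block $z_j'$ has the same covariance as $z_j$. Let $z''$ consist of the remaining blocks. Then $(D,z,z',z'')$ is a coordinate system for $\tilde L$, and $(z,z',z'')$ is circular over $D$.

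Rotating $z$ and $z'$ into each other preserves the covariances, hence the distribution. So there is an analytic flow on $\tilde L$ whose generator satisfies
\[
\partial z'=z,\qquad\partial z=-z',\qquad\partial z''=0,\qquad\partial|_D=0.
\]
The automorphism changing the signs of the $m$ new generators fixes $A_I$ and reverses this flow. Thus $\EE_I(\partial E_t)=0$ for $t\in I$. Proposition \ref{lift} gives a flow $\theta$ on $\tilde N$ which fixes $D$ and $z''$ and rotates $(z,z')$, with $\theta_{\pi/2}(z')=z$. By (C1) and (C2), $\tilde N=Q[z']=Q*_DD[z']$. Apply $\theta_{\pi/2}$ to this decomposition.
\end{proof}

\subsection{Stable freeness}
For a clique $\sigma\subseteq V$ let $P_\sigma^V$ be the projection of $\ell^2(W)$ onto $\ell^2(\{w\mid\DL(w)\cap V=\sigma\})$.

\begin{theorem}\label{induction}
For every $V\subseteq S$ there are $k\geq0$ and a partition $(r^V_\sigma)$ in $A_V^\an$, indexed by the cliques of $V$, such that $r_\sigma^V=P_\sigma^V+O(\lambda)$ and $A_V*\Phi_k$ is a graph algebra over $D_V=\mathrm{Span}\{r^V_\sigma\}$.
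\end{theorem}

\begin{proof}
We use induction on the number of generators, the empty set being trivial. Let $s\notin V$, let $I$ be its set of neighbors in $V$, and assume the statement for $V$ and $I$, with a common $k$. We prove it for $V^+=V\cup\{s\}$. Conjugating $D_V$ by an analytic unitary $1+O(\lambda)$ from Lemma \ref{calculus}(3), we may assume that
\[
r_\sigma^I=\sum_{\rho\cap I=\sigma}r_\rho^V.
\]
In particular $D_I\subseteq D_V$. Write $E=E_s$ and take $\theta$, $Q$ and $n$ from Theorem \ref{complement}, with $D=D_I$.

\emph{Step 1: Reduction to finite-dimensional free factors.} By \eqref{amalgam} and Theorem \ref{complement}, the algebra $\tilde M=A_{V^+}*\Phi_n$ satisfies
\[
\tilde M=\tilde N*_{A_I}(A_I\otimes C^*(E))=\theta_{\pi/2}(Q)*_{D_I}R,\qquad R=(A_I\otimes C^*(E))*\Phi_k.
\]
By induction and (C2), $\theta_{\pi/2}(Q)$ is a graph algebra over $\theta_{\pi/2}(D_V)$. Cut the circular generators of $R$ into blocks by $E$ and $1-E$. By (C4), the diagonal blocks generate, together with $A_I\otimes C^*(E)$, the direct sum of two copies of $A_I*\Phi_k$. The off-diagonal blocks are circular over this sum. Hence $R$ is a graph algebra over $D_I\otimes C^*(E)$. By (C1) and (C2),
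\[
\tilde M=A[x,y],\qquad A=\theta_{\pi/2}(D_V)*_{D_I}(D_I\otimes C^*(E)),
\]
where $x$ has supports in $\theta_{\pi/2}(D_V)$ and $y$ has supports in $D_I\otimes C^*(E)$. The tuple $(\theta_{\pi/2}(D_V),E,x,y)$ is a coordinate system.

\emph{Step 2: A path of partitions.} Let $d=\sum_{\sigma\nsubseteq I}r_\sigma^V$ and $d_t=\theta_t(d)$. Compression to $\ell^2(W_I)$ shows that $\EE_I(d)=O(\lambda)$. The flow commutes with the expectation onto $\tilde L$, which maps $d$ to $\EE_I(d)$. Hence $\EE_I(d_t)=\EE_I(\theta_t(\EE_I(d)))=O(\lambda)$ for all $t$.

In $L^2(\tilde N*_{A_I}(A_I\otimes C^*(E)))$ let $P$ be the projection onto the closed span of the reduced words starting with $T_s$. The operator $T_s$ maps the range of $1-P$ isometrically onto that of $P$, so $E=P+O(\lambda)$ as in \eqref{proj}. Since $P(d_t-\EE_I(d_t))P=0$, we obtain $Ed_tE=O(\lambda)$. Therefore
\[
E_t'=(E\vee d_t)-d_t=(1-d_t)(E-Ed_tE)^{-1}(1-d_t),
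\]
with the inverse taken in the corner of $E$, is an analytic projection. It depends norm continuously on $t$, commutes with $D_I$, and equals $E+O(\lambda^{1/2})$. Let $D(t)$ be spanned by the partition
\[
\theta_t(r_\sigma^V)\quad(\sigma\nsubseteq I),\qquad r_\sigma^IE_t'\quad(\sigma\subseteq I),\qquad\theta_t(r_\sigma^V)-r_\sigma^IE_t'\quad(\sigma\subseteq I).
\]
By Lemma \ref{calculus}(3), all $D(t)$ are conjugate by analytic unitaries of $\tilde M$.

\emph{Step 3: Conclusion.} The projections $r=r_\sigma^I$ are central in $A$. In $Ar$ the projection $Er$ is free from $\theta_{\pi/2}(D_V)r$, and $r-d_{\pi/2}r=\theta_{\pi/2}(r_\sigma^V)$ is minimal in the latter algebra. By Lemma \ref{jacobi}, $A$ is a graph algebra over $D(\pi/2)$. This algebra contains the supports of $x$. By Lemma \ref{calculus}(3), an analytic unitary of $A$ conjugates $D_I\otimes C^*(E)$ onto $C^*(D_I,E'_{\pi/2})\subseteq D(\pi/2)$. Conjugating $y$ by it and using (C2) and (C3), we see that $\tilde M$ is a graph algebra over $D(\pi/2)$, hence over $D(0)$.

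Finally, $D(0)\subseteq A_{V^+}^\an$. As $P_sP_\sigma^V=0$ for $\sigma\nsubseteq I$, we have $Ed=O(\lambda)$ and $E_0'=P_s+O(\lambda)$. So the three kinds of projections spanning $D(0)$ are within $O(\lambda)$ of $P_\sigma^{V^+}$, $P_{\sigma\cup\{s\}}^{V^+}$ and $P_\sigma^{V^+}$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
By Theorem \ref{induction}, $\Nq*\LF{\infty}$ is generated by $D_S$, a finite circular family over $D_S$, and infinitely many further free circular elements. Cut all of these into blocks by the minimal projections of $D_S$. The result is a circular family with countably infinitely many members for each ordered pair of minimal projections. The same description applies to $D_S*\LF{\infty}$, which is $\LF{\infty}$ by (F1).
\end{proof}

\subsection{The isomorphism class of the Hecke factor}
Assume now that $(W,S)$ is irreducible with $|S|\geq3$. Write $M=\Nq$ and $\Mq=Mz$, where $z$ is central and $M(1-z)$ is finite-dimensional \cite[Theorem A]{RS}. To remove the stabilization we use the following lemma.

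\begin{lemma}\label{absorb}
There is a non-zero projection $y\leq z$ with $yMy\cong yMy*\LF{\infty}$.
\end{lemma}

\begin{proof}
Pick $s\in S$, with set of neighbors $I$, and put $L=A_I''$ and $N=A_{S\setminus\{s\}}''$. The projection $p=\bigwedge_{t\in I}(1-E_t)$ is non-zero, because the $E_t$ have small trace. It is central and minimal in $L$. With $C=\CC p\oplus\CC(1-p)$ and $L_1=\CC p\oplus(L(1-p)\otimes\CC^2)$ we have
\[
L\otimes\CC^2=L_1*_C(\CC^2\oplus\CC(1-p)).
\]
By \eqref{amalgam} and \eqref{corner}, $pMp=B*\CC^2$ for $B=p(N*_LL_1)p$.

By irreducibility, $s$ lies in an infinite dihedral special subgroup meeting $W_I$ trivially. Hence $\ell^2(W)$ is an infinite multiple of the $L$-module $\ell^2(W_I)$, and $p$ has infinite rank. As $1-z$ has finite rank, $pz\neq0$. So $pMp$ is not of type I, which forces $\dim B\geq3$. Choose a finite-dimensional unital subalgebra $B_0\subseteq B$ with $\dim B_0\geq3$. Then $pMp=B*_{B_0}K$ with $K=B_0*\CC^2$. By (F1), $K$ has a central projection $y$ with $Ky\cong\LF{r}$, $r>1$. Since $Ky$ is diffuse, $y\leq z$.

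Let $\tilde K=(Ky*\LF{\infty})\oplus K(p-y)$. By (F4) there is an isomorphism $K\to\tilde K$ which is the identity on $K(p-y)$. Trace-preserving embeddings of a finite-dimensional algebra into a $\mathrm{II}_1$-factor are unitarily conjugate, so we may arrange that it fixes $B_0$. It extends to an isomorphism
\[
pMp=B*_{B_0}K\longrightarrow B*_{B_0}\tilde K=pMp*_K\tilde K
\]
fixing $y$. Compress by $y$ and apply \eqref{corner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (F1), (F2) and Theorem \ref{stable},
\[
Mz*\LF{\infty}\cong z(M*\LF{\infty})z\cong\LF{\infty}.
\]
Lemma \ref{absorb} and two applications of (F3) give, for sufficiently small $t>0$,
\[
(Mz)^t\cong(Mz)^t*\LF{\infty}\cong(Mz*\LF{\infty})^t\cong\LF{\infty}.
\]
Hence $Mz\cong\LF{\infty}\cong\LF{2}$, by (F1) and (F4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{transition}]
The system is irreducible, right-angled and word hyperbolic, so Theorem \ref{main} applies. As a cocompact lattice in $\mathrm{Isom}(\mathbb{H}^3)$, the group is finitely presented and residually finite, and its first $L^2$-Betti number vanishes (see \cite{Lueck}). By \cite{ShBetti}, $\mathcal{L}(W)$ is strongly $1$-bounded. It is therefore not an interpolated free group factor \cite{Jung}.
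\end{proof}

\begin{corollary}
Let $(W,S)$ and $q_0$ be as in Theorem \ref{main}. Let $G$ be a closed, type preserving, strongly transitive automorphism group of a locally finite building of type $(W,S)$ whose panels contain at least $q_0+1$ chambers. Let $B$ be the stabilizer of a chamber. Then the type $\mathrm{II}$ part of the von Neumann algebra generated by $G$ on $\ell^2(G/B)$ is $\LF{2}\mathbin{\overline{\otimes}}\mathcal{B}(\ell^2)$.
\end{corollary}

\begin{proof}
By \cite[Corollary B]{RS} and its proof, this part is a $\mathrm{II}_\infty$-factor whose commutant is isomorphic to $\Mq$, where an $s$-panel has $q_s+1$ chambers. It is thus an infinite amplification of $\Mq^{\mathrm{op}}\cong\LF{2}$.
\end{proof}

\begin{remark}
Hyperbolicity cannot simply be dropped from Theorem \ref{main}. If the commutation graph contains an induced $K_{2,3}$, then $\Nq$ contains $(\CC^2*\CC^2)\mathbin{\overline{\otimes}}(\CC^2*\CC^2*\CC^2)$. A corner of $\Mq$ then contains a diffuse subalgebra with non-injective relative commutant. By Ozawa's solidity theorem \cite{Ozawa}, $\Mq$ is not a free group factor for any $q$. We do not know whether the theorem extends to all irreducible right-angled systems of rank at least three with no subgroup $\mathbb{Z}\times\mathbb{F}_2$.
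\end{remark}

\end{document}
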